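# NONEQUILIBRIUM POTENTIAL FOR THE KPZ EQUATION IN ANY DIMENSION AND AT ANY COUPLING

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the nonequilibrium potential of the Kardar-Parisi-Zhang (KPZ) equation in the thermodynamic limit, for every dimension and every coupling strength. The noise is white in time and has smooth, finite-range correlations in space. On a torus of side $L$, the stationary probability of a macroscopic profile $Lg(x/L)$ is $\exp\{-L\Phi[g]+o(L)\}$, in the sense of a full large deviation principle. The functional $\Phi$ is the least action of a network of moving point sources, and it is a Lyapunov functional of the macroscopic dynamics. We evaluate it for a class of mounds and obtain the exponential tail of the stationary height range. We also prove that $\Phi$ is nonlocal in every dimension, including $d=1$.

## 1. Introduction

Systems driven away from equilibrium have no Boltzmann formula for their stationary states. The closest substitute for a free energy is the *nonequilibrium potential* (NEP) [Freidlin & Wentzell, 1984; Graham, 1987]. It plays two roles: it does not increase along the deterministic dynamics, and it gives the exponential weight of stationary fluctuations. Many functionals may play the first role, but the second singles out one.

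For growing interfaces the basic model is the KPZ equation [Kardar, Parisi & Zhang, 1986],

$$\partial_t h=\nu\nabla^2h+\frac{\lambda}{2}|\nabla h|^2+\xi .\tag{1}$$

Wio [2009] showed that its drift is a gradient flow, with a height-dependent mobility, of the Lyapunov functional $\mathcal F[h]\propto\int e^{\lambda h/\nu}|\nabla h|^2$. He also proposed a stationary weight for arbitrary dimension, written as a line integral of the drift in function space (see also [Wio *et al.*, 2014]). That expression was presented as formal, and it does not define a function of $h$. Indeed, the linearization $\lambda\nabla h\cdot\nabla$ of the nonlinear term is not symmetric, so the line integral depends on the path.

The stationary law is known to be Brownian for white noise in $d=1$ [Bertini & Giacomin, 1997]. For smooth noise on a torus there are ergodicity theorems in any dimension [Gu & Komorowski, 2021], but they give no formula for the law. Weak-noise methods have produced a picture of localized growth modes [Fogedby, 2006] and tails of the height at one point [Kolokolov & Korshunov, 2008; Meerson *et al.*, 2018]. To our knowledge, the stationary weight of a whole profile has not been determined for $d\ge2$ at fixed noise strength.

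Here we obtain that weight, using the system size as the only large parameter:

$$\mathbb P_{\rm st}\big(h\approx Lg(\cdot/L)+\text{const}\big)=e^{-L\Phi[g]+o(L)} .\tag{2}$$

The functional $\Phi$ plays both roles of a NEP. The result covers the strong coupling regime, and the exponent is proportional to $L$ in every dimension.

The closest rigorous results are large deviation principles for random metrics: the directed landscape [Das *et al.*, 2024], first-passage percolation [Verges, 2024] and last-passage percolation [Agarwal, 2025]. From them we take the idea that deviations at linear speed are carried by "highways" whose costs add. Its one-dimensional ancestor is the Jensen-Varadhan theory [Varadhan, 2004]. Those works do not treat the stationary state of Eq. (1), and our proofs do not use their theorems.

In Section 2 we construct $\Phi$ and establish its basic properties. In Section 3 we prove Eq. (2) and work out two applications. Section 4 shows that $\Phi$ is nonlocal, and Section 5 contains final remarks.

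## 2. The Kardar-Parisi-Zhang Potential

### 2.1 Derivation

For $\lambda\neq0$, rescaling height and time brings Eq. (1) to the form

$$\partial_th=\tfrac12\nabla^2h+\tfrac12|\nabla h|^2+\xi .\tag{3}$$

We take $\xi$ to be the spatial convolution of space-time white noise with any nonzero $\psi\in C_c^\infty(\mathbb R^d)$. Its spatial covariance is $R(x)=\int\psi(x+y)\psi(y)\,dy$, and we write $R_0=R(0)$. The amplitude of $\psi$ is the coupling constant and is unrestricted. The noise lives either on $\mathbb R^d$ or on a torus of large side $L$, in which case we extend it periodically. Constants $c,C$ never depend on $L$.

The Hopf-Cole field $\phi=e^h$ obeys the Feynman-Kac formula

$$\phi(t_0+t,y)=\int_{\mathbb R^d}\phi(t_0,x)\,P_t(y-x)\,W_t(x,y)\,dx ,\tag{4}$$

where $P_t$ is the heat kernel. To define $W_t$, let $B$ be a Brownian bridge from $0$ to $0$ of duration $t$. For an event $A$ concerning $B$, put

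$$W^A_t(x,y)=\mathbb E_B\big[1_Ae^{H_{x,y}}\big],\qquad H_{x,y}=\int_0^t\xi\big(t_0+s,\;x+\tfrac st(y-x)+B_s\big)\,ds .\tag{5}$$

We write $W_t$ when there is no restriction, and $W^K_t$ when $A=\{\sup|B|\le K\}$. The law of $\xi$ is invariant under Galilean shears, so $W_t^A$ is a stationary field in $(x,y)\in\mathbb R^{2d}$. Omitted arguments mean $x=y=0$.

**Lemma 1.** *Let $\mathbb P_B(A)>0$, and let $\Omega_a$ be the oscillation of $\log W^A_t$ on a cube of side $a\le1$ in $\mathbb R^{2d}$. For $|q|\ge1$,*

$$\mathbb E\,e^{c\Omega_a/a}\le Ce^{Ct},\qquad \mathbb E\sup_{\text{unit cube}}(W_t^A)^q\le C_qe^{C_qt}\,\mathbb P_B(A)^q .\tag{6}$$

*Proof.* Put $F=\log W_t^A$, and let $\mathbb E_A$ be the bridge expectation conditioned on $A$. For $z,z'\in\mathbb R^{2d}$ at distance $\theta\le1$, the Gaussian variable $V=(H_{z'}-H_z)/\theta$ has variance at most $Ct$. Two uses of Jensen's inequality give

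$$e^{(F(z')-F(z))/\theta}\le\frac{\mathbb E_Ae^{H_z+V}}{\mathbb E_Ae^{H_z}}\le\mathbb E_Ae^{H_z+V}\;\mathbb E_Ae^{-H_z}.$$

Hence $\mathbb E\,e^{|F(z')-F(z)|/\theta}\le2e^{Ct}$.

Let $V_j$ be the largest such difference quotient between neighbouring dyadic points of generation $j$ in the cube. Then $\mathbb Ee^{V_j}\le C4^{dj}e^{Ct}$. Dyadic chaining gives a continuous version of $F$ with $c\Omega_a/a\le\sum_{j\ge0}2^{-j-1}V_j$, and Hölder's inequality yields the first bound.

For the second, Jensen's inequality gives $\mathbb E(W_t^A)^{2q}\le\mathbb P_B(A)^{2q}e^{2q^2R_0t}$. Cover the unit cube by cubes of side at most $c/(2|q|)$ and apply Cauchy-Schwarz. ∎

The model will enter $\Phi$ only through the growth velocity and the moment Lyapunov exponents on $\mathbb R^d$,

$$v=\lim_{t\to\infty}\frac1t\,\mathbb E\log W_t,\qquad\gamma(p)=\lim_{t\to\infty}\frac1t\log\mathbb E\,W_t^p\quad(p\ge0).\tag{7}$$

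These limits exist by a standard argument [Comets, 2017]. The variable $W_{t+t'}$ is an average, over the intermediate point, of products of independent copies of $W_t$ and $W_{t'}$. By Jensen's inequality, $\mathbb E\log W_t\ge0$ is superadditive. Likewise, $\log\mathbb EW_t^p$ is superadditive for $p\le1$ and subadditive for $p\ge1$.

We define the cost per unit time of an excess growth velocity $\alpha\ge0$ by

$$J(\alpha)=\sup_{p\ge0}\big[p(v+\alpha)-\gamma(p)\big].\tag{8}$$

The next lemma is a version, with confined paths, of known one-point estimates for polymers (compare [Ben-Ari, 2009]). The use of parallel channels for the lower tail goes back to [Kesten, 1986].

**Lemma 2.** *The function $J$ is finite, convex, continuous and strictly increasing, with $J(0)=0$ and*

$$J(\alpha)\ge\frac{\alpha^2}{2R_0},\qquad J(\alpha)\sim\frac{\alpha^2}{2R_0}\quad(\alpha\to\infty).\tag{9}$$

*On $\mathbb R^d$ we have $\mathbb P(\log W_t\ge(v+\alpha)t)\le e^{-tJ(\alpha)+o(t)}$. Given $\alpha\ge0$ and $\eta,M>0$, for all large $K$ and $t$,*

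$$\begin{aligned}\mathbb P\big(\log W_t^K\ge(v+\alpha-\eta)t\big)&\ge e^{-t(J(\alpha)+\eta)},\\ \mathbb P\big(\log W^K_t\le(v-\eta)t\big)&\le e^{-Mt}.\end{aligned}\tag{10}$$

*Proof.* As a function of the white noise, $\log W_t$ is Lipschitz with constant $\sqrt{R_0t}$. Jensen's inequality and Gaussian concentration therefore give $pv\le\gamma(p)\le pv+R_0p^2/2$.

For an integer $n$ and independent bridges $B^i$,
$$\mathbb EW_t^n=\mathbb E_B\exp\Big\{\tfrac12\sum_{i,j\le n}\int_0^tR(B^i_s-B^j_s)\,ds\Big\}.$$
Confining a bridge to a ball of radius $a$ has probability at least $e^{-Ct/a^2}$ for large $t$. Taking $a=n^{-1/4}$ gives $\gamma(n)\ge R_0n^2/2-Cn^{3/2}$. Since $\gamma$ is convex and nondecreasing, $\gamma(p)\sim R_0p^2/2$. The properties of $J$ follow, and the upper bound on the upper tail is Chebyshev's inequality.

To prove (10), fix a block length $m$. Put $Q=[0,m^{-2}]^d$ and $Y=\min_{Q\times Q}\log W_m^{K_m}$.

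First take $K_m=\infty$. Then $0\le\log W_m-Y\le\Omega_{m^{-2}}$, and Lemma 1 gives $\mathbb Ee^{q\Omega_{m^{-2}}}\to1$ for each $q$. By Hölder's inequality,
$$m^{-1}\mathbb EY\to v,\qquad\gamma_m(p):=m^{-1}\log\mathbb Ee^{pY}\to\gamma(p).$$
By Lemma 1, $W_m^K\uparrow W_m$ uniformly on $Q\times Q$. We can thus choose finite $K_m$ for which these limits still hold for rational $p$. By convexity they then hold locally uniformly in $p>0$. It follows that
$$\limsup_{m\to\infty}\ \sup_{p\ge0}\,[p(v+\alpha)-\gamma_m(p)]\le J(\alpha).$$
Here small $p$ are controlled by $\gamma_m(p)\ge p\,\mathbb EY/m$, and large $p$ by convexity and $\gamma(p)/p\to\infty$.

Split $[0,t]$ into a first block of length $m$, then $n$ middle blocks of length $m$, and a last block of length in $[m,2m)$. Take $N$ fixed, widely separated translates $Q_j$ of $Q$. For a given $j$, keep only the paths that lie in $Q_j$ at all the dividing times and stay within $K_m$ of each chord. For $K$ large and independent of $t$, this gives

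$$\log W_t^K\ge\sum_{i=1}^nY_{ij}-Cn\log m+Z_j,\qquad j=1,\dots,N.\tag{11}$$

The $Y_{ij}$ are independent copies of $Y$. The term $Z_j$ collects the two end blocks. By Lemma 1, each of its negative exponential moments is bounded in $t$, so $\mathbb P(Z_j<-\eta t/8)$ decays faster than any exponential.

Choose $m$ so large that $C\log m\le\eta m/4$, that $\mathbb EY\ge m(v-\eta/4)$, and that the supremum above is at most $J(\alpha)+\eta/2$. Cramér's theorem for the event $\sum_iY_{i1}\ge nm(v+\alpha)$ gives the first bound in (10). The $N$ events $\sum_iY_{ij}\le nm(v-\eta/2)$ are independent, and each has probability at most $e^{-ct}$. Taking $N>M/c$ gives the second bound. ∎

We now pass to macroscopic variables. Let $\mathbb T=\mathbb R^d/\mathbb Z^d$, with distance $|x-y|$ and diameter $D=\sqrt d/2$. Profiles are elements of $\mathcal X=C(\mathbb T)/\mathbb R$, with norm $\|g\|=\min_c\max|g-c|$. From here on, $s\ge0$ denotes time counted *backwards* from the observation.

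A *network* consists of finitely many paths $\pi_i\in H^1([0,T];\mathbb T)$ with integrable intensities $\alpha_i(s)\ge0$, for some finite $T$. Its source field is
$$b(s,y)=\max\{\alpha_i(s):\pi_i(s)=y\},$$
with $b=0$ off the paths and for $s>T$. The profile it generates, and its action, are

$$G_b(x)=\sup_{\omega(0)=x}\int_0^\infty\!\big[b(s,\omega(s))-\tfrac12|\dot\omega(s)|^2\big]ds,\qquad\mathcal A[b]=\int_0^\infty\!\sum_{y\in\mathbb T}J(b(s,y))\,ds .\tag{12}$$

Thus $G_b$ is grown from a flat state by the inviscid KPZ equation with point sources. The potential is

$$\boxed{\ \Phi[g]=\lim_{\delta\downarrow0}\ \inf\big\{\mathcal A[b]:\ \|G_b-g\|\le\delta\big\}.\ }\tag{13}$$

### 2.2 Some Properties

**Lemma 3.** *Let $b$ be a network of finite action.*

*(a) For every $\theta>0$, $\;|G_b(x)-G_b(y)|\le D|x-y|/\theta+(2R_0\theta\mathcal A[b])^{1/2}$.*

*(b) The supremum in (12) is attained. If $b^\kappa(s,y)=\max_{|y'-y|\le\kappa}b(s,y')$, then $G_{b^\kappa}\to G_b$ uniformly as $\kappa\to0$.*

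*(c) Let $U\ge0$ on $[0,T]\times\mathbb T$ satisfy*

$$U(s,y)\ge U(s',y')-\frac{|y-y'|^2}{2(s'-s)}\qquad(s<s').\tag{14}$$

*Suppose that $\alpha_i=\frac12|\dot\pi_i|^2-\frac d{ds}U(s,\pi_i(s))$ almost everywhere on $\{\alpha_i>0\}$, for each $i$. Then $G_b\le U(0,\cdot)$.*

*Proof.* (a) Switch off the sources on $[0,\theta]$. This changes $G_b$ by at most $\int_0^\theta\max_yb\,ds$, which is at most $(2R_0\theta\mathcal A[b])^{1/2}$ by (9). The new profile is a supremum of functions $\text{const}-|x-z|^2/2\theta$, each of which is $D/\theta$-Lipschitz.

(b) Take $\kappa_j\to0$, possibly all zero, and nearly optimal paths $\omega_j$ for $b^{\kappa_j}$ starting at $x_j\to x$. Their kinetic energies are bounded, so a subsequence converges on $[0,T]$ to a path $\omega$, uniformly and weakly in $H^1$. We have $\limsup b^{\kappa_j}(s,\omega_j(s))\le b(s,\omega(s))$. By Fatou's lemma and lower semicontinuity of the energy, $\limsup G_{b^{\kappa_j}}(x_j)$ is at most the value of $\omega$. Both claims follow, since $G_b$ is continuous.

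(c) For any path $\omega$, the function $\mu(s)=\int_0^s\frac12|\dot\omega|^2-U(s,\omega(s))$ is nondecreasing by (14). Almost everywhere on $\{\omega=\pi_i,\ \alpha_i>0\}$ the derivatives along the two paths agree, so $\dot\mu=\alpha_i$ there. Hence $\int_0^Tb(s,\omega)\,ds\le\mu(T)-\mu(0)$. Since $U(T,\cdot)\ge0$, the claim follows. ∎

Three properties of $\Phi$ are now easy to check.

*Compact sublevel sets.* The functional $\Phi$ is lower semicontinuous by construction. Its sublevel sets are compact by Lemma 3(a) and the Arzelà-Ascoli theorem.

*Lyapunov property.* The macroscopic dynamics $\partial_tg=\frac12|\nabla g|^2$ is solved by $\mathcal S_tg(x)=\max_y[g(y)-|x-y|^2/2t]$. Moving a network a time $t$ into the past preserves its action and turns $G_b$ into $\mathcal S_tG_b$. Since $\mathcal S_t$ does not increase distances,
$$\Phi[\mathcal S_tg]\le\Phi[g].$$

*Finiteness on a dense set.* Let $\min g=0$. Place static sources of intensity $g(x_i)/\zeta$ at finitely many points $x_i$ during $[\theta,\theta+\zeta]$. As $\zeta\to0$, visiting two of them becomes too costly, and $G_b$ tends uniformly to the positive part of $\max_i[g(x_i)-|x-x_i|^2/2\theta]$. This is close to $g$ if $\theta$ is small and the $x_i$ are dense enough.

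## 3. Probability Distribution of the Profile

### 3.1 General Aspects

**Theorem 1.** *Let $d\ge1$ and $\psi\ne0$ be arbitrary. Let $h$ solve Eq. (3) on the torus of side $L$, started from any continuous data at time $-t_L$, where $t_L/L\to\infty$. Put $g_L(x)=h(0,Lx)/L$. For every Borel set $E\subset\mathcal X$,*

$$-\inf_{E^\circ}\Phi\le\liminf_{L\to\infty}\frac{\log\mathbb P(g_L\in E)}L\le\limsup_{L\to\infty}\frac{\log\mathbb P(g_L\in E)}L\le-\inf_{\bar E}\Phi .\tag{15}$$

*In particular, (15) holds in the stationary state.*

We first reduce Eq. (4) to a maximization problem. Fix a small time step $\tau$ and put $r=\tau^{1/4}<1/10$. Slab $k$ is the time interval $[-(k+1)\tau L,-k\tau L]$. For $x,y\in\mathbb T$ with $|x-y|\le r$, lifted to nearby points of $\mathbb R^d$, define

$$u_k(y)=\frac{h(-k\tau L,Ly)}L+vk\tau,\qquad X_k(x,y)=\Big[\frac1L\log W^{rL}_{\tau L}(Lx,Ly)-v\tau\Big]_+ ,\tag{16}$$

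where $W$ uses the noise of slab $k$. Let $S_k(z)$ be the maximum of $X_k(x,y)$ over $|y-z|\le r$ and $|x-y|\le r$.

For large $L$, the variable $S_k(z)$ depends only on the white noise in slab $k$ within distance $4rL$ of $Lz$. It therefore has the same law as on $\mathbb R^d$. Such variables are independent if they belong to different slabs or to points more than $8r$ apart.

By Lemma 1, outside an event of probability $e^{-cL^2}$, the field $\log W^{rL}_{\tau L}$ oscillates by at most $1$ on each of the polynomially many grid cubes of side $L^{-2}$ that cover the relevant pairs. We call this the *regularity event*. Lemma 2, the continuity of $J$ and a union bound over the grid give, for $\alpha\ge0$,

$$\mathbb P\big(X_k(x,y)\ge\tau\alpha\big)=e^{-L\tau J(\alpha)+o(L)},\qquad\mathbb P\big(S_k(z)\ge\tau\alpha\big)=e^{-L\tau J(\alpha)+o(L)} .\tag{17}$$

**Lemma 4.** *For every $M$ there are $C_M$ and $\tau_M$ with the following property. Fix $\tau\le\tau_M$ and an integer $N$. For large $L$, with probability at least $1-e^{-ML}$, all $k\le N$ satisfy $\operatorname{osc}u_k\le C_M$, $X_k\le r$, and*

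$$\sup_y\Big|u_k(y)-\max_{|x-y|\le r}\Big[u_{k+1}(x)-\frac{|x-y|^2}{2\tau}+X_k(x,y)\Big]\Big|\le\tau^2 .\tag{18}$$

*Proof.* Let $\mathcal Z(x,y)$ be the periodization of the kernel in (4) for duration $L$. Lemma 1 with $q=\pm1$ gives $\mathbb E\sup\mathcal Z^{\pm1}\le e^{CL}$. Whatever the earlier profile was, $\operatorname{osc}h\le\log(\sup\mathcal Z/\inf\mathcal Z)$. By Markov's inequality, $\operatorname{osc}u_k\le C_M$ except with probability $e^{-(M+1)L}$, where $C_M$ does not depend on $\tau$.

In slab $k$, discard from (4) the steps longer than $rL$ and the bridges with $\sup|B|>rL$. Let $\Delta(y)$ be the integral over $x$ of the discarded kernel. Lemma 1 and Gaussian tails give
$$\mathbb E\sup_y\Delta(y)\le L^C\exp\{C\tau L-cLr^2/\tau\}.$$
Since $r^2/\tau=\tau^{-1/2}$, for small $\tau$ we have $\sup\Delta\le e^{-(C_M+2)L}$ except with probability $e^{-(M+1)L}$. By (9) and (17), the same is true of the bound $X_k\le r$. By (10) and regularity, it is also true of the bound $L^{-1}\log W_{\tau L}^{rL}\ge v\tau-\tau^2/2$ for all retained pairs.

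Assume all these events, and regularity, for $k\le N+2$. The retained part of (4) is at least $\frac12e^{-L}\min\phi$. The discarded part is at most $e^{-(C_M+2)L}\max\phi\le e^{-2L}\min\phi$. So the retained part is at least half of the total.

By regularity, it follows that $Lu_k$ varies by $O(1)$ over distances $L^{-3}$ in $\mathbb T$, for $k\le N+1$. For $k\le N$, the retained integral therefore equals the maximum of its integrand up to a power of $L$. Taking logarithms gives (18). ∎

When $r^2/2\tau>C_M$, the maximum of $u_1(x)-|x-y|^2/2\tau$ over all of $\mathbb T$ is attained at $|x-y|\le r$. This maximum is a $D/\tau$-Lipschitz function of $y$, and by (18) it is within $r+\tau^2$ of $u_0=g_L$. Hence, for all $M,\delta>0$, there is $\Lambda$ such that for large $L$

$$\mathbb P\big(g_L\text{ is not within }\delta\text{ of a }\Lambda\text{-Lipschitz function}\big)\le e^{-ML}.\tag{19}$$

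This implies exponential tightness along any sequence $L\to\infty$. Apply (19) with $M+n$ and $\delta=1/n$, and enlarge the compact set of $\Lambda$-Lipschitz profiles to handle the finitely many small $L$. The intersection over $n$ of the closed $1/n$-neighbourhoods of these sets is compact, and its complement has probability at most $e^{-ML}$.

By the standard reduction [Dembo & Zeitouni, 1998, Lemma 1.2.18], it remains to prove the two bounds for small balls.

### 3.2 The Upper Bound

Fix $g$ with $\min g=0$, and suppose that
$$I:=-\lim_{\delta\downarrow0}\limsup_{L\to\infty}L^{-1}\log\mathbb P(\|g_L-g\|<\delta)$$
is finite. We show that $\Phi[g]\le I$ by extracting a network from a realization of the noise.

*Step 1: discrete paths.* Fix $T>0$ and points $x_1,\dots,x_n\in\mathbb T$. Take $M=I+1$, a small $\tau=T/N$, and a finite $r$-net $\mathcal N\subset\mathbb T$.

Consider a realization in the event of Lemma 4 with $\|g_L-g\|<\tau^2$. Add one constant to all the $u_k$ so that $|u_0-g|\le\tau^2$. Put $x_i^0=x_i$, and let $x_i^{k+1}$ be a maximizer in (18) for $y=x_i^k$.

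For each $i$ and $k<N$, record a point $z_{ik}\in\mathcal N$ within $r$ of $x_i^k$, together with the number
$$\alpha_{ik}=\tau\big\lfloor X_k(x_i^{k+1},x_i^k)/\tau^2\big\rfloor .$$
The number of possible records is finite and independent of $L$. A record implies the event that $S_k(z_{ik})\ge\tau\alpha_{ik}$ for all $i,k$. So, for some record that actually occurs, this event has probability at least $e^{-LI-o(L)}$ along a sequence of $L$.

Call a set $\Sigma$ of indices *separated in slab $k$* if the points $z_{ik}$, $i\in\Sigma$, are more than $8r$ apart. Independence and (17) give

$$\sum_{k<N}\tau\max_{\Sigma\text{ separated}}\ \sum_{i\in\Sigma}J(\alpha_{ik})\le I .\tag{20}$$

For each $\tau$, fix one realization with this record. The rest of the argument is deterministic.

*Step 2: the limit $\tau\to0$.* Let $\pi_i^\tau$ interpolate the points $x_i^k$ linearly. With $k=\lfloor s/\tau\rfloor$, put $\alpha_i^\tau(s)=\alpha_{ik}$ and $a_i^\tau(s)=u_k(x_i^k)$. Summing (18) gives

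$$a_i^\tau(s)=g(x_i)-\int_0^{k\tau}\big[\alpha_i^\tau-\tfrac12|\dot\pi_i^\tau|^2\big]+O(\tau).\tag{21}$$

By (9) and (20), the $\alpha_i^\tau$ are bounded in $L^2$. Choosing $x=y$ in (18) shows that $a_i^\tau\le\max g+O(\tau)$. Then (21) bounds the kinetic energies.

Pass to a subsequence along which $\alpha_i^\tau\rightharpoonup\bar\alpha_i$ in $L^2$, and $\pi_i^\tau\to\pi_i$ uniformly and weakly in $H^1$. By Helly's theorem we may also assume that $a_i^\tau\to a_i$ pointwise.

Applying (18) along straight lines and using $X_k\ge0$, we obtain for $s<s'$ and all $x$

$$a_i(s)\ge a_j(s')-\frac{|\pi_i(s)-\pi_j(s')|^2}{2(s'-s)},\qquad g(x)\ge a_j(s')-\frac{|x-\pi_j(s')|^2}{2s'} .\tag{22}$$

The first inequality, together with (21) and lower semicontinuity of the energy, gives

$$-\int_s^{s'}\tfrac12|\dot\pi_i|^2\ \le\ a_i(s)-a_i(s')\ \le\ \int_s^{s'}\big[\bar\alpha_i-\tfrac12|\dot\pi_i|^2\big].\tag{23}$$

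So $a_i$ is absolutely continuous, and $0\le\frac12|\dot\pi_i|^2-\dot a_i\le\bar\alpha_i$.

Let $\theta_i$ be the first zero of $a_i$, or $T$ if there is none. Let $b$ be the network with paths $\pi_i$ and intensities
$$\alpha_i=\big(\tfrac12|\dot\pi_i|^2-\dot a_i\big)1_{[0,\theta_i)} .$$

*Step 3: its action.* Let $\Sigma(s)$ contain, for each point occupied at time $s$, the least index that attains the maximum defining $b$. Let $\Theta_\kappa$ be the set of times at which distinct occupied points are more than $\kappa$ apart.

For small $\tau$ and every $s\in\Theta_\kappa$, the set $\Sigma(s)$ is separated in slab $\lfloor s/\tau\rfloor$. So (20) gives
$$\int_{\Theta_\kappa}\sum_{i\in\Sigma(s)}J(\alpha_i^\tau(s))\,ds\le I .$$
Since $J$ is convex and nonnegative, this bound passes to the weak limits $\bar\alpha_i\ge\alpha_i$. Letting $\kappa\to0$ gives $\mathcal A[b]\le I$.

*Step 4: its profile.* Put $U(T,\cdot)=0$ and, for $s<T$,
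$$U(s,y)=\Big[\sup_{j,\ s<s'\le T}\Big(a_j(s')-\frac{|y-\pi_j(s')|^2}{2(s'-s)}\Big)\Big]_+ .$$
This function satisfies (14), and $U(0,\cdot)\le g$ by (22). For $s<\theta_i$ we have $U(s,\pi_i(s))=a_i(s)$: one inequality is (22), and the other follows by letting $s'\downarrow s$ with $j=i$. Lemma 3(c) now gives $G_b\le g$.

Following $\pi_i$ until $\theta_i$ and then resting gives $G_b(x_i)\ge g(x_i)-a_i(\theta_i)$. Either $a_i(\theta_i)=0$, or $\theta_i=T$. In the latter case, (22) at a minimum point of $g$ gives $a_i(T)\le D^2/2T$.

Thus $G_b\le g$ everywhere, and $G_b\ge g-D^2/2T$ at the points $x_i$. By Lemma 3(a), $G_b$ has a modulus of continuity that depends only on $I$. Taking $T$ large and the $x_i$ dense makes $\|G_b-g\|$ arbitrarily small. Hence $\Phi[g]\le I$.

### 3.3 The Lower Bound

Let $b$ be a network of finite action; we may take its horizon $T$ to be an integer. By (13), it suffices to show that for every $\delta>0$
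$$\mathbb P\big(\|g_L-G_b\|\le7\delta\big)\ge e^{-L\mathcal A[b]-o(L)} .$$

*Step 1: disjoint arcs.* Put $M=\mathcal A[b]+1$ and take $\Lambda$ from (19). Choose distinct points $x_1,\dots,x_n$ so dense that $G_b$, and every $\Lambda$-Lipschitz function, changes by at most $\delta$ between any point and the nearest $x_i$.

Take optimal paths $\omega_i$ from the $x_i$. Modify them in order, so that $\omega_i$ follows an earlier path from the first time $s_i$ at which it meets one. Put $s_i=T$ if there is no meeting. The paths remain optimal, because every terminal piece of an optimal path is optimal.

Choose dyadic rationals $s_i'\in[0,s_i)$ with
$$\sum_i\int_{s_i'}^{s_i}\max_yb(s,y)\,ds<\delta .$$
At equal times, the arcs $\omega_i|_{[0,s_i']}$ stay at least some distance $\kappa>0$ apart. Finally, fix an integer $T'>T$ with $D^2/(2(T'-T))\le\delta$.

*Step 2: planting the sources.* Take a small $\tau$ that is a power of $1/2$, such that all $s_i'$ are multiples of $\tau$ and $16r<\kappa$. Put $N=T'/\tau$ and $y_{ik}=\omega_i(k\tau)$. Within one slab, each $\omega_i$ moves by at most $C\sqrt\tau\le r$.

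Call $(i,k)$ *active* if $(k+1)\tau\le s_i'$. In that case let $\alpha_{ik}$ be the mean of $b(s,\omega_i(s))$ over $[k\tau,(k+1)\tau]$. Let $\mathcal P$ be the event that
$$X_k(y_{i,k+1},y_{ik})\ge\tau\alpha_{ik}\quad\text{for all active }(i,k).$$
These conditions are independent. By (17) and Jensen's inequality,

$$\mathbb P(\mathcal P)=\exp\Big\{-L\sum_{\rm active}\tau J(\alpha_{ik})+o(L)\Big\}\ge e^{-L\mathcal A[b]-o(L)} .\tag{24}$$

We must exclude additional growth. For $z$ in a finite $r$-net $\mathcal N$, put $\beta_k(z)=\alpha_{ik}$ if an active $y_{ik}$ lies within $8r$ of $z$, and $\beta_k(z)=0$ otherwise. There is at most one such $i$, and $S_k(z)$ is independent of all the other conditions in $\mathcal P$. With $\beta=\beta_k(z)$, Eq. (17) gives

$$\mathbb P\big(S_k(z)\ge\tau(\beta+\tau)\,\big|\,\mathcal P\big)\le e^{-L\tau[J(\beta+\tau)-J(\beta)]+o(L)} .\tag{25}$$

This tends to zero because $J$ is strictly increasing. Since $M>\mathcal A[b]$, the following hold together with probability at least $e^{-L\mathcal A[b]-o(L)}$:

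- the event $\mathcal P$;
- the bounds $S_k(z)\le\tau\beta_k(z)+\tau^2$ for all $k<N$ and $z\in\mathcal N$;
- the conclusions of Lemma 4;
- $g_L$ is within $\delta$ of a $\Lambda$-Lipschitz function.

We work on this event, and normalize heights so that $\max u_N=0$.

*Step 3: the resulting profile.* Start from any $x$, follow maximizers $x^k$ in (18), and let $\omega$ be their linear interpolation. Let $z\in\mathcal N$ be within $r$ of $x^k$. If $\beta_k(z)$ comes from the active pair $(i,k)$, then $\omega$ stays within $11r$ of $\omega_i$ throughout that slab. In every case, therefore,
$$X_k(x^{k+1},x^k)\le\int_{k\tau}^{(k+1)\tau}b^{11r}(s,\omega(s))\,ds+\tau^2 .$$
Summing (18) gives $u_0\le G_{b^{11r}}+2T'\tau$. By Lemma 3(b), this is at most $G_b+\delta$ when $\tau$ is small.

For the opposite bound, apply (18) along the points $y_{ik}$ up to time $T$, and then along a straight line to a maximum point of $u_N$. The straight part costs at most $\delta$. The chords have no more kinetic energy than $\omega_i$.

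In a slab with $k\tau<T$, let $j$ be the least index with $y_{jk}=y_{ik}$. Then $k\tau<s_j$, and $\omega_i=\omega_j$ from time $k\tau$ on. If $(j,k)$ is active, $\mathcal P$ supplies the full gain $\int b(s,\omega_i)\,ds$ of that slab. Otherwise the slab lies in $[s_j',s_j+\tau]$, and for small $\tau$ all such slabs together lose less than $\delta$.

Hence $u_0(x_i)\ge G_b(x_i)-3\delta$ for small $\tau$. By the choice of the $x_i$, we get $u_0\ge G_b-7\delta$ everywhere. This completes the proof of Theorem 1. ∎

### 3.4 Application: Mounds and the Height Range

The variational problem (13) can be solved in two cases of interest. Both involve the *line tension*

$$\sigma(\rho)=\int_0^\rho J'(u^2/2)\,du ,\tag{26}$$

where $J'$ is the right derivative. By (9) and convexity, $\sigma(\rho)>0$ for $\rho>0$, and $\sigma(\rho)\sim\rho^3/6R_0$ as $\rho\to\infty$.

**Theorem 2.** *The following hold in every dimension.*

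*(a) Let $f$ be convex, nonincreasing and Lipschitz on $[0,\infty)$, and constant beyond some $\ell\le1/2$. For the mound $g(x)=f(|x|)$,*

$$\Phi[g]=\int_0^\ell\sigma\big(|f'(z)|\big)\,dz .\tag{27}$$

*(b) In the stationary state, for every $a>0$,*

$$\lim_{L\to\infty}\frac1L\log\mathbb P\big(\max h-\min h\ge aL\big)=-D\,\sigma(a/D).\tag{28}$$

*Moreover, $\Phi[g]\ge D\,\sigma(\operatorname{osc}g/D)$ for all $g$, so $\Phi$ vanishes only at the flat profile.*

*Proof.* We first construct a network, allowing any $\ell\le D$. Let
$$m(s)=\max_{z\ge0}\big[f(0)-f(z)-z^2/2s\big],$$
with maximizer $z(s)$. Put $\alpha(s)=m'(s)=z(s)^2/2s^2$.

Write $\rho=-f'$, using the right derivative. By concavity, $z(s)/s>u$ exactly when $\rho(us)>u$. These times $s$ form an initial interval of length $|\{\rho>u\}|/u$. Therefore $\alpha$ is bounded and nonincreasing, and
$$\int_0^\infty J(\alpha(s))\,ds=\int_0^\infty J'(u^2/2)\,\big|\{\rho>u\}\big|\,du=\int_0^\ell\sigma(\rho(z))\,dz .$$

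Place one static source of intensity $\alpha$ at the origin. A path does best by going straight to the source and staying there. The generated profile is thus
$$\sup_s\big[m(\infty)-m(s)-|x|^2/2s\big]=f(|x|)-f(\ell).$$
The supremum is reached at $s=|x|/\rho(|x|)$, or in the corresponding limit. Cutting off the source at time $T$ changes the profile by at most $\ell^2/2T$. This proves "$\le$" in (27), for all $\ell\le D$.

For the converse, let $b$ be any network with $\|G_b-g\|\le\delta$, and let $\omega$ be an optimal path from a point $x_0$. A path from $x$ can go straight to $\omega(s)$ and follow $\omega$ afterwards. Comparing the two paths gives

$$\int_0^sb(s',\omega(s'))\,ds'\ge g(x_0)-g(x)-\frac{|x-\omega(s)|^2-|x_0-\omega(s)|^2}{2s}-2\delta .\tag{29}$$

In case (a), take $x_0=0$. Take $x$ at distance $z(s)\le1/2$ from the origin, on the ray through the shortest lift of $\omega(s)$. The right side of (29) is then at least $m(s)-2\delta$, so
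$$\int_0^s\big[b(s',\omega(s'))-\alpha(s')\big]ds'\ge-2\delta .$$
By convexity, $J(b)\ge J(\alpha)+J'(\alpha)(b-\alpha)$. The function $J'(\alpha(s))$ is nonnegative and nonincreasing, so it is a superposition of indicators of initial intervals. Integrating gives
$$\mathcal A[b]\ge\int_0^\infty J(\alpha)\,ds-2\delta\,J'(\alpha(0+)).$$
Letting $\delta\to0$ proves (a).

In case (b), take $f(z)=a(1-z/D)_+$. The construction gives a profile of range $a$ with $\Phi\le D\sigma(a/D)$. For this $f$, the intensity $\alpha$ is constant up to time $D^2/a$, and $m(s)=a-D^2/2s$ afterwards.

Now let $g$ be any profile of range at least $a$. In (29), take $x_0$ and $x$ to be a maximum point and a minimum point of $g$. This gives the bound $m(s)-2\delta$ for all $s\ge D^2/a$. Only these times occur in the superposition, so the same argument yields $\Phi[g]\ge D\sigma(a/D)$. Equation (28) follows from Theorem 1 and the continuity of $\sigma$. ∎

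For large $a$, the rate in (28) is asymptotic to $2a^3/(3dR_0)$. A cubic tail is familiar from instanton calculations for velocity differences in the forced Burgers equation [Gurarie & Migdal, 1996]. The quadratic growth of $J$ behind it agrees with the optimal-fluctuation analysis of [Kolokolov & Korshunov, 2008].

White noise in $d=1$ lies outside our hypotheses, but it provides a check of the formulas. There $\gamma(p)-vp=p^3/24$ [Das & Tsai, 2021], which gives $\sigma(\rho)=\rho^2$. Equation (27) becomes the Brownian action $\frac12\int g'^2$. The rate in (28) becomes $2a^2$, the exponent in Kuiper's law for the range of a Brownian bridge [Kuiper, 1960].

## 4. Non Locality

It is natural to ask whether $\Phi$ is the integral of a free energy density, as it is for white noise in $d=1$.

**Theorem 3.** *For every $d\ge1$ and every admissible $\psi$, there is no function $w$ such that $\Phi[g]=\int_{\mathbb T}w(\nabla g)\,dx$ for all Lipschitz $g$.*

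*Proof.* Such a $w$ would satisfy $w(0)=0$. On the cones $\rho(\ell-|x|)_+$ with $\ell\le1/2$, the integral would then be proportional to $\ell^d$. By (27), the true value is $\ell\sigma(\rho)$. This settles $d\ge2$.

For $d=1$, compare the peak $g_+=\rho(\frac14-|x|)_+$ with the notch $g_-=\rho\min(|x|,\frac14)$. They have the same distribution of slopes, so a local functional gives them equal values. By (27), as $\rho\to\infty$,
$$\Phi[g_+]=\frac{\sigma(\rho)}4\sim\frac{16}{384}\,\frac{\rho^3}{R_0}.$$

To build the notch, use two sources at $\pm(\frac14+\frac{\rho s}2)$, each of intensity $\rho^2/8$. They meet at the point $\frac12$ at time $s_1=1/(2\rho)$. After that, use one static source there, of intensity $1/(8s^2)$, up to a large time $T$.

The function $U(s,y)=\min_x[g_-(x)+|x-y|^2/2s]$, with $U(0,\cdot)=g_-$, satisfies (14). It equals $\rho/4$ along the moving sources and $1/(8s)$ along the static one. Lemma 3(c) gives $G_b\le g_-$.

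A path from $|x|\ge\frac14$ can wait for a source and then follow it, with net gain $\rho/4-1/(8T)$. A path from $|x|<\frac14$ can run outwards at speed $\rho$. It catches a source by time $s_1$, at cost $\rho(\frac14-|x|)$. Hence $G_b\ge g_--1/(8T)$.

Letting $T\to\infty$ and using (9),
$$\Phi[g_-]\le\frac{J(\rho^2/8)}\rho+\frac12\int_0^\rho\frac{J(u^2/2)}{u^2}\,du\sim\frac{11}{384}\,\frac{\rho^3}{R_0}.$$
So $\Phi[g_-]<\Phi[g_+]$ for large $\rho$. ∎

In the normalization of Eq. (3), a steep one-dimensional notch is thus exponentially more likely than the corresponding peak. With the white-noise $J$, the expressions for the peak and the notch both equal $\rho^2/4$, as they should. Nonlocal potentials are known for systems driven at their boundaries [Derrida *et al.*, 2001]. Here the nonlocality appears in a translation-invariant system.

For $d\ge2$ there is also no finite extensive free energy for tilts. Let $F$ be any smooth vector field on $\mathbb T$ with $\nabla\cdot F\not\equiv0$, however small. In the stationary state,
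$$\lim_{L\to\infty}\frac1{L^d}\log\mathbb E\exp\Big\{\int_{[0,L]^d}F(x/L)\cdot\nabla h\,dx\Big\}=+\infty .$$
To see this, note that the exponent equals $-L^d\int g_L\nabla\cdot F$. For each $K$, the set $\{g:-\int g\,\nabla\cdot F>K\}$ is open and nonempty. Since $\Phi$ is finite on a dense set, Theorem 1 gives this set probability at least $e^{-C_KL}$. The lower limit is therefore at least $K$. For a Gaussian weight $\exp\{-c\int|\nabla h|^2\}$, by contrast, the limit is finite.

## 5. Conclusions

We have constructed a functional that is both a Lyapunov functional of the macroscopic KPZ dynamics and the large deviation rate of the stationary state. The result holds in every dimension and at every coupling strength. Rare profiles are built by sources concentrated on space-time curves, which explains why their cost is proportional to $L$ in every dimension. The same description gives the cost of convex mounds and the tail of the height range, and it rules out a local free energy density.

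The result has two limitations. It gives probabilities to exponential order for height differences of order $L$, so it does not determine the roughness exponent. It also expresses everything through the single function $\gamma(p)$, for which we have bounds and asymptotics but no closed form. Kinetic equations without Galilean invariance, such as those with the nonlocal kernels of [Wio, 2009], are not covered. For them we expect a cost $J$ that also depends on the velocity of the source.

## References

Agarwal P. [2025] "Large deviation principle for last passage percolation models", arXiv:2504.17172.

Ben-Ari I. [2009] "Large deviations for partition functions of directed polymers in an IID field", *Ann. Inst. H. Poincaré Probab. Statist.* **45**, 770-792.

Bertini L. & Giacomin G. [1997] "Stochastic Burgers and KPZ equations from particle systems", *Commun. Math. Phys.* **183**, 571-607.

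Comets F. [2017] *Directed Polymers in Random Environments*, Lecture Notes in Mathematics **2175** (Springer, Cham).

Das S., Dauvergne D. & Virág B. [2024] "Upper tail large deviations of the directed landscape", arXiv:2405.14924.

Das S. & Tsai L.-C. [2021] "Fractional moments of the stochastic heat equation", *Ann. Inst. H. Poincaré Probab. Statist.* **57**, 778-799.

Dembo A. & Zeitouni O. [1998] *Large Deviations Techniques and Applications*, 2nd ed. (Springer, New York).

Derrida B., Lebowitz J.L. & Speer E.R. [2001] "Free energy functional for nonequilibrium systems: An exactly solvable case", *Phys. Rev. Lett.* **87**, 150601.

Fogedby H.C. [2006] "Kardar-Parisi-Zhang equation in the weak noise limit: Pattern formation and upper critical dimension", *Phys. Rev. E* **73**, 031104.

Freidlin M.I. & Wentzell A.D. [1984] *Random Perturbations of Dynamical Systems* (Springer, New York).

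Graham R. [1987] in *Instabilities and Nonequilibrium Structures*, Eds. Tirapegui E. & Villarroel D. (Reidel, Dordrecht).

Gu Y. & Komorowski T. [2021] "KPZ on torus: Gaussian fluctuations", arXiv:2104.13540.

Gurarie V. & Migdal A. [1996] "Instantons in the Burgers equation", *Phys. Rev. E* **54**, 4908.

Kardar M., Parisi G. & Zhang Y.-C. [1986] "Dynamic scaling of growing interfaces", *Phys. Rev. Lett.* **56**, 889-892.

Kesten H. [1986] "Aspects of first passage percolation", in Lecture Notes in Mathematics **1180** (Springer, Berlin), 125-264.

Kolokolov I.V. & Korshunov S.E. [2008] "Universal and non-universal tails of distribution functions in the directed polymer and KPZ problems", arXiv:0805.0402.

Kuiper N.H. [1960] "Tests concerning random points on a circle", *Proc. Kon. Ned. Akad. Wet. A* **63**, 38-47.

Meerson B., Sasorov P.V. & Vilenkin A. [2018] "Nonequilibrium steady state of a weakly-driven Kardar-Parisi-Zhang equation", arXiv:1712.10186.

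Varadhan S.R.S. [2004] "Large deviations for the asymmetric simple exclusion process", *Adv. Stud. Pure Math.* **39**, 1-27.

Verges J. [2024] "Large deviation principle at speed $n$ for the random metric in first-passage percolation", arXiv:2412.03320.

Wio H.S. [2009] "Variational formulation for the KPZ and related kinetic equations", arXiv:0911.4800.

Wio H.S., Deza R.R., Escudero C. & Revelli J.A. [2014] "Invited review: KPZ. Recent developments via a variational formulation", arXiv:1401.6425.
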